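\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ct}{\mathfrak{t}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\spl}{\mathfrak{sp}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\di}{\partial}
\newcommand{\ot}{\otimes}
\newcommand{\we}{\wedge}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\ad}{\mathop{\rm ad}\nolimits}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\Qed}{\hfill\rule{1ex}{1ex}\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{The strong monodromy conjecture for\\ nilpotent cones of types $A$, $B$ and $C$}
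\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{i}

Let $I$ be the ideal generated by polynomials $f_1,\dots,f_r$ in $N$ variables over a number field $F\subset\C$. Let $K$ be a $p$-adic field containing $F$, with $q$ elements in its residue field. For a test function $\phi$ on $K^N$, that is, a locally constant function with compact support, the {\it local zeta function\/} of $I$ is
$$
Z_\phi(s)=\int_{K^N}\phi(X)\,\max_i|f_i(X)|^s\,dX .
$$
It is a rational function of $q^{-s}$; see~\cite{I,VZ}. Its poles govern the number of solutions of $f_1=\dots=f_r=0$ modulo high powers of the prime.

A second invariant of $I$ is the {\it Bernstein--Sato polynomial\/} $b_I(s)$. Take variables $t_1,\dots,t_r$ with partial derivatives $\di_1,\dots,\di_r$ and put $\theta=\sum t_i\di_i$. Then $b_I$ is the monic polynomial of least degree for which there are finitely many polynomial differential operators $P_{\mu\nu}$ on $\C^N$, indexed by multi-indices with $|\mu|=|\nu|+1$, such that
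\begin{equation}\label{bs}
\bigl(b_I(\theta)u\bigr)(f_1,\dots,f_r)=\sum_{\mu,\nu}P_{\mu\nu}\Bigl(\bigl(t^\mu\di^\nu u\bigr)(f_1,\dots,f_r)\Bigr)
\end{equation}
for all $u\in\C[t]$. With $u=t_1^{s_1}\cdots t_r^{s_r}$ this is the functional equation of Budur, Musta\c t\u a and Saito~\cite{BMS}. For $r=1$ it is the familiar $b(s)f^s=P(s)f^{s+1}$.

Igusa's {\it strong monodromy conjecture\/} predicts that, for almost all $p$, the real part of each pole of $Z_\phi(s)$ is a root of $b_I(s)$; see~\cite{D,HMY}. Loeser~\cite{L} proved it for plane curves. Monomial ideals were treated by Howald, Musta\c t\u a and Yuen~\cite{HMY}, and maximal minors and sub-maximal Pfaffians by L\H orincz, Raicu, Walther and Weyman~\cite{LRWW}. The case of hyperplane arrangements was settled recently by Davis--Yang~\cite{DY} and Wu~\cite{Wu}, after earlier work that includes the topological version for Weyl arrangements due to Bapat and Walters~\cite{BW}. Bath--Veys~\cite{BV} and Saito~\cite{Sa} have studied homogeneous polynomials whose projective zero locus has only isolated weighted homogeneous singularities.

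The nilpotent cone of a reductive Lie algebra $\g$ is the complete intersection cut out by the basic invariants. It is singular in codimension two, and as far as we know the conjecture has been open for it outside very small rank. We prove it for the nilpotent cones of $\gl_n$, $\spl_{2n}$ and $\so_{2n+1}$, for all $n$ and all $p$. This comes from Theorem~\ref{main}, which applies to any sequence of invariants of these algebras satisfying a transversality condition on the Cartan subalgebra. If the degrees are large enough it applies to every reductive $\g$. The theorem gives an explicit list of rational numbers, indexed by nilpotent orbits, which contains the real parts of all the poles and consists of roots.

The poles are located by scaling on Slodowy slices, applied to the polynomial $\sum y_if_i$ considered by Musta\c t\u a~\cite{Mu}. The roots are harder to obtain. For a homogeneous polynomial it is known that a root appears as soon as the volume form gives a nonzero class in the cohomology of the Milnor fiber; see Walther~\cite{Wa}. A criterion for the corresponding root of a homogeneous ideal is given by Chen and Zuo~\cite{CZ}. We use Harish-Chandra's homomorphism to move the question to the Cartan subalgebra, where the volume form is replaced by a Weyl group covariant of least degree. To see that its class is nonzero we work in a complex of quasi-invariant differential forms. Its terms are free modules by a theorem of Berest and Chalykh~\cite{BC}, and this permits a descent argument modeled on Greuel's treatment~\cite{G} of isolated complete intersection singularities.

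Section~\ref{nc} deals with ideals generated by traces of consecutive powers of a matrix. These include the ideals of the three nilpotent cones as well as the hypersurfaces $\tr X^k=0$.

\section{Preliminaries}\label{p}

Let $\g$ be a split reductive Lie algebra over $\mathbb Q$ with adjoint group $G$, split Cartan subalgebra $\ct$ of dimension $n$, and Weyl group $W$. We take complex points unless another field is named. Put $\cO=\C[\ct]$ and let $\Delta\in\cO$ be the product of the positive roots. An invariant polynomial on $\g$ and its restriction to $\ct$ are denoted by the same letter. For a nilpotent element $e$ with centralizer $\g^e$ set
\begin{equation}\label{De}
\ell(e)=\tfrac12(\dim\g^e-n),\qquad
D(e)=\tfrac12(\dim\g+\dim\g^e)=\ell(e)+\deg\Delta+n .
\end{equation}

Let $f_1,\dots,f_r$, with $r\le n$, be homogeneous $G$-invariant polynomials on $\g$ defined over $F$, of degrees $0<k_1<\dots<k_r$. We call this sequence {\it transversal\/} if, for each $m\le r$, the restrictions of $f_1,\dots,f_m$ to $\ct$ have linearly independent differentials at all their nonzero common zeros.

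\begin{lem}\label{tr}
A transversal sequence is a regular sequence in $\cO$. Moreover, for each $m\le r$ the following hold.
\begin{enumerate}
\item[\rm(a)] The forms $df_1,\dots,df_m$ are linearly independent at every nonzero point of $\ct$ where $f_1,\dots,f_{m-1}$ vanish.
\item[\rm(b)] $\Delta$ is not a zero divisor in $\cO/(f_1,\dots,f_{m-1})$.
\end{enumerate}
\end{lem}

\Proof The zero set of $f_1,\dots,f_r$ in $\ct$ has dimension $n-r$, which gives the first claim. A dependence in (a) would express $df_m$ through $df_1,\dots,df_{m-1}$. Evaluating on the Euler vector field, we would get $f_m=0$ at that point, against transversality.

The ring in (b) is Cohen--Macaulay of positive dimension. So it is enough to see that no component of its spectrum lies in a root hyperplane $\beta=0$. At a nonzero point of that hyperplane the tangent space of the spectrum is the common kernel of $df_1,\dots,df_{m-1}$, and the spectrum is smooth there. By invariance this kernel contains the coroot $\beta^\vee$, which is not in the hyperplane.\Qed

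In particular, $\cO$ is flat over $\C[t]$ under $t_i\mapsto f_i$. If $\cF$ is a module over the Weyl algebra in $t_1,\dots,t_r$, then the chain rule makes
$$
M=\cO\ot_{\C[t]}\cF
$$
a module over the differential operators on $\ct$. The group $W$ acts on $M$ through $\cO$, and we write $u$ for $1\ot u$.

Let $\cA$ be the algebra of $W$-invariant polynomial differential operators on $\ct$. We need two facts about it. By Harish-Chandra~\cite{HC}, for every $G$-invariant polynomial differential operator $P$ on $\g$ there is $P'\in\cA$ such that $\Delta\cdot(P\psi)|_\ct=P'(\Delta\cdot\psi|_\ct)$ for all invariant polynomials $\psi$. By Levasseur and Stafford~\cite{LS}, $\cA$ is generated by $\cO^W$ and the invariant operators with constant coefficients. If $L$ is the Laplacian of a nondegenerate invariant form and $\psi$ is homogeneous of degree $j$, then $(\ad L)^j\psi=2^jj!\,\psi(\di)$. Hence $\cO^W$ and $L$ already generate $\cA$.

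\begin{lem}\label{rad}
There are operators $P_{\mu\nu}\in\cA$, homogeneous of degree $\sum_ik_i(\nu_i-\mu_i)$, such that for every $\cF$ and every $u\in\cF$ the identity
\begin{equation}\label{radeq}
\Delta\, b_I(\theta)u=\sum_{|\mu|=|\nu|+1}P_{\mu\nu}\bigl(\Delta\, t^\mu\di^\nu u\bigr)
\end{equation}
holds in $M$.
\end{lem}

\Proof Since the $f_i$ are invariant, the operators in~(\ref{bs}) can be replaced by their $G$-invariant components. Harish-Chandra's theorem then gives~(\ref{radeq}) for $u\in\C[t]$. Taking $u$ to be a monomial and comparing degrees, we may keep only the homogeneous components of the stated degrees. Both sides have the form $\sum_\kappa a_\kappa\di^\kappa u$ with $a_\kappa\in\cO$. They agree for all polynomials $u$, so the coefficients $a_\kappa$ agree, and the identity holds for any $\cF$.\Qed

Now let $V$ be a nonzero finite-dimensional $W$-module. A {\it covariant\/} is an element of $(\cO\ot V)^W$. The module of $V$-valued {\it quasi-invariants\/} is
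$$
Q=\{v\in\cO\ot V\ :\ (1-s_\beta)v\in\beta^2\cO\ot V\ \mbox{ for all roots }\beta\},
$$
where the reflection $s_\beta$ acts on the factor $V$ only. It is stable under the diagonal action of $W$ and contains $\Delta^2\cO\ot V$. Scalar quasi-invariants go back to Chalykh and Veselov~\cite{CV}. The following is the multiplicity one case of a result of Berest and Chalykh~\cite{BC}, who show that $Q$ is a direct sum of standard modules over a rational Cherednik algebra.

\begin{thm}[Freeness Theorem]\label{free}
The graded $\cO$-module $Q$ is free.
\end{thm}

Let $\Omega^i$ be the module of polynomial $i$-forms on $\ct$, let $x_1,\dots,x_n$ be orthonormal coordinates, and write $dx=dx_1\we\dots\we dx_n$. We give $x_j$ and $dx_j$ {\it weight\/} one and $V$ weight zero. Put
$$
C^i=(Q\ot_\cO\Omega^i)^W\subset\Omega^i\ot V .
$$
These spaces are stable under exterior multiplication by invariant forms, and under the contraction $\iota$ with the Euler vector field.

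\begin{lem}\label{cx}
We have $dC^i\subset C^{i+1}$, and $C^n$ consists of the forms $h\Delta\,dx$ with $h$ a covariant.
\end{lem}

\Proof Let $\eta\in C^i$ and write $(1-s_\beta)\eta=\beta^2\eta'$. As $\eta$ is invariant, $\eta'$ changes sign under pullback by $s_\beta$. So it is the sum of a multiple of $\beta$ and a multiple of $d\beta$. Therefore $d(\beta^2\eta')=2\beta\,d\beta\we\eta'+\beta^2d\eta'$ is divisible by $\beta^2$.

Next, let $v\,dx$ be an invariant $V$-valued $n$-form. Then $(1+s_\beta)v$ is odd and $(1-s_\beta)v$ is even under the reflection of $\ct$. The first is divisible by $\beta$, and the second is divisible by $\beta^2$ exactly when it is divisible by $\beta$. Thus $v\in Q$ if and only if $\Delta$ divides $v$.\Qed

\section{Locating the poles and the roots}\label{pr}

For $1\le m\le r$ and a nilpotent element $e\in\g$ define
$$
\alpha_m(e)=\frac1{k_m}\Bigl(D(e)+\sum_{i<m}(k_m-k_i)\Bigr).
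$$
Let $\Sigma$ be the finite set of all $\alpha_m(e)$ such that the differential of $f_m$ on $\g$ vanishes at $e$.

\begin{thm}\label{main}
Let $I\subset\C[\g]$ be generated by a transversal sequence $f_1,\dots,f_r$. Suppose that either
\begin{enumerate}
\item[\rm(i)] $\g$ is $\gl_n$, $\spl_{2n}$ or $\so_{2n+1}$, or
\item[\rm(ii)] $k_1$ is larger than the degrees of all the basic invariants of $\g$.
\end{enumerate}
Then for every $p$-adic field $K\supset F$ and every test function $\phi$ on $\g(K)$, each pole of $Z_\phi(s)$ has real part $-\alpha$ for some $\alpha\in\Sigma\cup\{r\}$. Furthermore, $b_I(-\alpha)=0$ for all $\alpha\in\Sigma\cup\{r\}$. So the strong monodromy conjecture holds for $I$.
\end{thm}

Three special cases show the range of the statement.
\begin{enumerate}
\item For $r=1$, transversality says that $f_1$ has no nonzero critical point on $\ct$. The numbers in the theorem are then $1$ and the $D(e)/k_1$, where $e$ runs over the critical points of $f_1$ on $\g$.
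\item In case (i) the basic invariants form a transversal sequence; see Section~\ref{nc}. Then $I$ is the ideal of the nilpotent cone.
\item The invariants of a given degree divisible by $|W|$ have no common nonzero zero on $\ct$. By Bertini's theorem a general sequence with such degrees is transversal. So case (ii) provides examples for every $\g$, including the exceptional algebras.
\end{enumerate}

The proof is divided into six propositions. The first two concern the poles.

Let $\oo\subset K$ be the valuation ring and $\pi$ a uniformizer. Denote by $\cR$ the ring of rational functions of $q^{-s}$ all of whose poles in $s$ have real part in $-\Sigma$, and put $\cR'=(1-q^{-1-s})^{-1}\cR$. Consider a $K$-analytic function $\Gamma(w,z)$ of {\it variables\/} $w$ and {\it parameters\/} $z$. We call it {\it good\/} at a point if, for all test functions $\phi(w,z)$ supported in some neighborhood of the point, the map
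$$
z\longmapsto\int\phi(w,z)\,|\Gamma(w,z)|^s\,dw
$$
is locally constant with values in $\cR'$. The good points form an open set. By a partition of unity the same conclusion holds for any test function supported in that set.

Goodness is not affected by multiplying $\Gamma$ by a nonzero constant, by an analytic change of coordinates $(w,z)\mapsto(w'(w,z),z'(z))$, or by adding or deleting variables on which $\Gamma$ does not depend. It is preserved when some parameters are turned into variables. Also, $\Gamma$ is good wherever its differential in $w$ is nonzero, because $\Gamma$ can then be taken as one of the variables.

\begin{prop}\label{hom}
Let $\tau\in K^*$ act on the coordinates $w$ with positive integer weights of sum $a$, and on the coordinates $z$ with nonnegative integer weights, fixing a point $z_0$. Suppose that $\Gamma$ is a polynomial with
$$
\Gamma(\tau\cdot w,z)=\tau^k\,\Gamma(w,\tau\cdot z)
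$$
and that $a/k\in\Sigma$. If $\Gamma$ is good at $(w,z_0)$ for all small $w\ne0$, then it is good at $(0,z_0)$.
\end{prop}

\Proof Let $B$ be a small polydisc around $w=0$ and put $A=B\setminus\pi\cdot B$. Since $A$ is compact, there is a polydisc $P$ around $z_0$ such that $\Gamma$ is good on $A\times P$ and $Y(s)=\int_A|\Gamma(w,z)|^sdw$ does not depend on $z\in P$. We have $\pi\cdot P\subset P$, and $B\setminus\{0\}$ is the disjoint union of the sets $\pi^j\cdot A$ for $j\ge0$. Substituting $\pi^j\cdot w$ for $w$, we find that $\Gamma$ is good on $(B\setminus\{0\})\times P$, and that
$$
\int_B|\Gamma(w,z)|^s\,dw=\frac{Y(s)}{1-q^{-a-ks}}\in\cR'
$$
for all $z\in P$. A test function on $B\times P$ is a finite sum of products $\phi_1(w)\phi_2(z)$. Each $\phi_1$ is a constant plus a function vanishing near $0$, so the claim follows.\Qed

We apply this to the polynomial
$$
g(X,y)=y_1f_1(X)+\dots+y_rf_r(X)
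$$
on $\g(K)\times K^r$. Say that $g$ is {\it $m$-good\/} at a point if it is good there with $X,y_1,\dots,y_{m-1}$ as variables and $z=(y_m,\dots,y_r)$ as parameters. Put $z_0=(1,0,\dots,0)$.

\begin{prop}\label{good}
For each $m$ the function $g$ is $m$-good
\begin{enumerate}
\item[\rm(a)] at every point with $z=z_0$, and
\item[\rm(b)] at every point with $X$ nilpotent, $y_1=\dots=y_{m-1}=0$ and $y_m\ne0$.
\end{enumerate}
\end{prop}

\Proof We first recall some facts on slices from~\cite{Sl}. Complete a nilpotent $e\in\g(K)$ to an $\mathfrak{sl}_2$-triple $(e,H,e^-)$, with $H=e^-=0$ if $e=0$. Put $\rho(\tau)=\tau^{2-\ad H}$. This linear map fixes $e$, and
\begin{equation}\label{rho}
f_i(\rho(\tau)X)=\tau^{2k_i}f_i(X).
\end{equation}
The slice $S=e+\ker\ad e^-$ is transversal to the orbit of $e$. Any nilpotent element of $S$ other than $e$ has an orbit of larger dimension. An irreducible $\mathfrak{sl}_2$-summand of $\g$ of dimension $j$ contributes one coordinate on $S$, of $\rho$-weight $j+1$. So the weights on $S$ are positive with sum $2D(e)$.

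For a given $m$, (a) implies (b). Indeed, let $(e,y)$ be as in (b). By~(\ref{rho}), up to a linear change of coordinates and a constant factor, the germ of $g$ at $(e,y)$ is its germ at $(e,y')$, where $y'_i=\tau^{2(k_i-k_m)}y_i/y_m$. As $\tau\to0$ the point $y'$ tends to $(0,\dots,0,z_0)$, and goodness is an open condition.

We prove (a) by induction on $m$. We may assume that the differential of $g$ in the variables vanishes, that is,
$$
f_1(X)=\dots=f_{m-1}(X)=0,\qquad df_m(X)+\sum_{i<m}y_i\,df_i(X)=0 .
$$
These conditions on $X$ are closed and $G$-stable. So they also hold at the semisimple part of $X$, which can be conjugated into $\ct$ over an algebraic closure of $K$. By Lemma~\ref{tr}(a) this part is zero, and $X=e$ is nilpotent. If some $y_i$ with $i<m$ is nonzero, take the least such $i$. Then $g$ is $i$-good at our point by (b), and hence $m$-good.

It remains to treat the case $y_1=\dots=y_{m-1}=0$, in which $df_m(e)=0$. Here we use descending induction on the dimension of the orbit of $e$. Near $e$ the space $\g(K)$ is the product of $S(K)$ and a polydisc along which the invariants are constant. So we may replace $g$ by its restriction to $X\in S(K)$. Let $w=(X-e,y_1,\dots,y_{m-1})$. The cases already treated and the second induction show that this restriction is good at $(w,z_0)$ for all small $w\ne0$. Let $\tau$ act by $\rho(\tau)$ on $S$, and with weight $2|k_i-k_m|$ on $y_i$. Then Proposition~\ref{hom} applies with $k=2k_m$ and $a/k=\alpha_m(e)$. This number lies in $\Sigma$, because every nilpotent orbit has a point with algebraic coordinates.\Qed

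Now regard all the coordinates as variables. At a critical point of $g$ with $y\ne0$ the $f_i$ vanish and their differentials are dependent. By transversality $X$ is nilpotent, as above. So Proposition~\ref{good}(b) shows that $g$ is good wherever $y\ne0$. Since
$$
\int_{\oo^r\setminus\pi\oo^r}|g(X,y)|^s\,dy=\frac{(1-q^{-1})(1-q^{-r-s})}{1-q^{-1-s}}\,\max_i|f_i(X)|^s ,
$$
we conclude that $(1-q^{-r-s})Z_\phi(s)\in\cR$. This is the assertion of Theorem~\ref{main} about the poles.

\medskip

We turn to the roots. To get $-r$, take for $u$ in~(\ref{radeq}) the delta function at $t=0$. Then $\theta u=-ru$, while $t^\mu\di^\nu u=0$ for $|\mu|>|\nu|$. By flatness $\cO u\cong\cO/(f_1,\dots,f_r)$. The polynomial $\Delta$ is not in the ideal generated by the invariants of positive degree, so $\Delta u\ne0$. Hence $b_I(-r)=0$.

For the other roots, fix $m$, a $W$-module $V$, and a nonzero homogeneous covariant $h$ of the least possible degree. By Lemma~\ref{cx} the form
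$$
\omega=h\Delta\,dx
$$
has the least weight occurring in $C^n$. Call this weight $D$. We use the abbreviations
$$
f=f_m,\quad k=k_m,\quad J=(f_1,\dots,f_{m-1}),\quad R=\cO/J,
$$
$$
\Theta=df_1\we\dots\we df_{m-1},\qquad c=(D-k_1-\dots-k_{m-1})/k .
$$
Let $\cF$ be the tensor product of the modules $\C[\di_i]\delta(t_i)$ for $i<m$, the module $\C[t_m^{\pm1}]\,t_m^{-c}$, and the modules $\C[t_i]$ for $i>m$. Consider its element
$$
u=\delta(t_1)\cdots\delta(t_{m-1})\,t_m^{-c}.
$$

Let $M_l\subset M$ be the $\cO[1/f]$-submodule generated by the derivatives of $u$ in $t_1,\dots,t_{m-1}$ of order at most $l$. By flatness the associated graded module is $R[1/f][y_1,\dots,y_{m-1}]$, where $y_i$ now stands for the symbol of $\di_i$. So $\Delta$ acts injectively on $M$ by Lemma~\ref{tr}(b). Since $Q$ is free and contains $\Delta^2\cO\ot V$, the natural map $Q\ot_\cO M\to M\ot V$ is injective. Therefore
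$$
\cC^i=(Q\ot_\cO\Omega^i\ot_\cO M)^W=C^i\ot_{\C[t]}\cF
$$
is a subcomplex of the de Rham complex of $M\ot V$, with differential
$$
d(\eta\, v)=d\eta\, v+\sum_i df_i\we\eta\ \di_iv\qquad(\eta\in C^\bullet,\ v\in\cF).
$$
It inherits a filtration $\cC^i_l$ from $M$. Give $t_i$ weight $k_i$, $\di_i$ weight $-k_i$, and $u$ weight $-D$. By the choice of $c$, the operator $d\iota+\iota d$ multiplies a homogeneous element by its weight. Note that $\omega u$ has weight zero.

We write $P^t$ for the formal adjoint of a differential operator $P$.

\begin{prop}\label{parts}
For every covariant $h'$, every $v\in M^W$ and every $P\in\cA$,
$$
\bigl(h'\,P(\Delta v)-(P^th')\,\Delta v\bigr)\,dx\in d\cC^{n-1}.
$$
\end{prop}

\Proof The algebra $\cA$ preserves the space of covariants. It also preserves $\Delta M^W$, which is the space of skew elements of $M$. So the operators $P$ for which the claim holds form a subalgebra. This subalgebra contains $\cO^W$, and only $P=L$ has to be checked. In that case, with subscripts denoting derivatives in $x_j$, our form is the differential of the invariant form
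$$
\sum_j(-1)^{j-1}\bigl((h'\Delta_j-h'_j\Delta)\,v+h'\Delta\,v_j\bigr)\,dx_1\we\dots\we\widehat{dx_j}\we\dots\we dx_n .
$$
For a root $\beta$ write $(1-s_\beta)h'=\beta a$ and $\Delta=\beta b$. Applying $1-s_\beta$ to $h'\Delta$ and to $h'\Delta_j-h'_j\Delta$ gives $\beta^2ab$ and $\beta^2(ab_j-a_jb)$. So both coefficients lie in $Q$.\Qed

\begin{prop}\label{root}
If $\omega u\notin d\cC^{n-1}$, then $b_I(1-m-c)=0$.
\end{prop}

\Proof We have $\theta u=(1-m-c)u$. Multiply~(\ref{radeq}) by $h\,dx$. By Proposition~\ref{parts},
$$
b_I(1-m-c)\,\omega u\equiv\sum_{\mu,\nu}(P_{\mu\nu}^th)\,\Delta\,(t^\mu\di^\nu u)\,dx\pmod{d\cC^{n-1}} .
$$
If $t^\mu\di^\nu u\ne0$, then $\nu_i\ge\mu_i$ for $i<m$ and $\nu_i=0$ for $i>m$. As the $k_i$ increase, this gives
$$
\deg P_{\mu\nu}=\sum_ik_i(\nu_i-\mu_i)\le k\sum_i(\nu_i-\mu_i)=-k .
$$
Then $P_{\mu\nu}^th$ is a covariant of smaller degree than $h$, so it is zero. Thus every term on the right vanishes.\Qed

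The next step replaces exactness by a divisibility property of $\omega$.

\begin{prop}\label{desc}
If $\omega u\in d\cC^{n-1}$, then $\omega=df\we\eta$ for some $\eta\in C^{n-1}$ of weight $D-k$.
\end{prop}

\Proof Let $\omega u=d\xi$ with $\xi\in\cC^{n-1}_l$ of weight zero. We proceed in three steps.

{\sl Step 1: lowering $l$.} On the associated graded complex, $d$ induces exterior multiplication by $\sum_{i<m}y_i\,df_i$. Locally on the spectrum of $R[1/f]$ the forms $df_1,\dots,df_{m-1}$ are part of a basis of the $1$-forms. Since $Q$ is free, before taking invariants we locally have a direct sum of Koszul complexes of $y_1,\dots,y_{m-1}$. These are exact in positive $y$-degree, and exactness survives taking $W$-invariants.

The symbol of $\xi$ is a cycle, because $\omega u\in\cC^n_0$. So if $l>0$ we can lower $l$ by subtracting an exact form from $\xi$. We may therefore assume $\xi\in\cC^{n-1}_0$. The cycle condition now reads $df_i\we\xi=0$ for $i<m$.

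The $n$-form $\psi=df\we\xi/(kf)$ has weight zero, so $d\iota\psi=0$. Moreover $df_i\we\iota\psi=k_if_i\psi$, which is zero for $i<m$ and equals $df\we\xi$ for $i=m$. Subtracting $\iota\psi$ from $\xi$, we arrange that
\begin{equation}\label{kill}
\xi\in\cC^{n-1}_0\quad\mbox{and}\quad df_i\we\xi=0\ \mbox{ for }i=1,\dots,m .
\end{equation}

{\sl Step 2: division.} The ring $R$ is Cohen--Macaulay of dimension $n-m+1$. By Lemma~\ref{tr}(a) the maximal minors of the $m\times n$ Jacobian matrix of $f_1,\dots,f_m$ generate an ideal of $R$ of depth at least $n-m+1$. So the Buchsbaum--Rim complex of this matrix is exact~\cite[Theorem A2.10]{E}. Its exactness at the term $R^n$ says that an $(n-1)$-form over $R$ whose products with $df_1,\dots,df_m$ vanish is a multiple of $df\we\Theta$. This remains true after tensoring with the free module $Q$ and taking invariants.

Take any $\xi$ of weight zero satisfying~(\ref{kill}), and write it as $\xi=\eta f^{-j}u$ with $\eta\in C^{n-1}$ homogeneous and $j\ge0$. Since $f$ is not a zero divisor in $R$, we get $\eta\equiv df\we\Theta\we\zeta$ modulo $J$ for a homogeneous $\zeta\in C^{n-m-1}$, where $C^{-1}=0$. Hence
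\begin{equation}\label{dxi}
d\xi=\pm\, df\we\Theta\we d\zeta\ f^{-j}u .
\end{equation}
For the form $\xi$ of Step~1 this gives, after adjusting the sign of $\zeta$,
\begin{equation}\label{star}
f^j\omega\equiv df\we\Theta\we d\zeta\pmod{JC^n}.
\end{equation}

{\sl Step 3: lowering $j$.} The form $\omega$ is not in $JC^n$, since it has the least weight in $C^n$. So the left side of~(\ref{star}) is nonzero modulo $J$, and $d\zeta\ne0$. Consequently the weight of $\zeta$ is positive. This weight equals $k(j+c-1)$, and so $j+c-1\ne0$.

Suppose that $j\ge1$, and put
$$
\xi'=\Bigl(\Theta\we d\zeta-\frac1k\,f^{j-1}\iota\omega\Bigr)f^{1-j}u .
$$
This element has weight zero, and it satisfies~(\ref{kill}) by~(\ref{star}). Since $d\iota(\omega u)=0$, we have
$$
d\xi'=(1-j-c)\,df\we\Theta\we d\zeta\ f^{-j}u=(1-j-c)\,\omega u .
$$
Comparing this with~(\ref{dxi}) for $\xi'$, we obtain a congruence~(\ref{star}) with $j-1$ in place of $j$. So we may take $j=0$. Now $JC^n$ has no nonzero element of weight $D$, so~(\ref{star}) is an equality. Thus $\eta=\Theta\we d\zeta$ is the required form.\Qed

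It remains to choose $V$.

\begin{prop}\label{choice}
Assume {\rm(i)} or {\rm(ii)}, and let $e$ be a nilpotent element with $df_m(e)=0$. Then $V$ and $h$ can be chosen so that $\deg h=\ell(e)$ and $\omega$ is not of the form $df\we\eta$ with $\eta\in C^{n-1}$ of weight $D-k$.
\end{prop}

\Proof For any choice of $V$, a form $\eta\in C^{n-1}$ of weight $D-k$ satisfies
\begin{equation}\label{low}
d\eta=0\quad\mbox{and}\quad d\psi\we\eta=0\ \mbox{ for all $\psi\in\cO^W$ of degree less than $k$,}
\end{equation}
because these are elements of $C^n$ of weight less than $D$.

{\sl Case 1.} Suppose that $f$ is a polynomial in invariants of smaller degree, as always happens under (ii). Then $df\we\eta=0$ by~(\ref{low}), so any $V$ with $\deg h=\ell(e)$ will do. We take the Springer representation attached to $e$ and the trivial local system. By Borho and MacPherson~\cite{BM} it occurs in $\cO$ in degree $\ell(e)$ and in no smaller degree.

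In the remaining cases (i) holds, and $f$ is a nonzero multiple of $\tr X^k$ plus a polynomial in invariants of smaller degree. Here $k$ is even unless $\g=\gl_n$. The second summand has zero differential at $e$, so $e^{k-1}=0$. Thus the Jordan type of $e$ has at most $k-1$ columns. Let $a_1\ge\dots\ge a_{k-1}\ge0$ be their lengths. We use the usual coordinates on $\ct$, and refer to~\cite{CM} for the possible Jordan types and for $\dim\g^e$.

The module $V$ will come from Macdonald's construction~\cite{Ma}. Let $\Delta'$ be the product of the positive roots of a reflection subgroup $W'\subset W$. Let $V$ be dual to the span of $W\Delta'$, and let $h$ be the covariant given by the inclusion $V^*\subset\cO$. Any nonzero $W$-map $V^*\to\cO$ sends $\Delta'$ to a nonzero $W'$-skew polynomial, which is divisible by $\Delta'$. So $h$ has the least possible degree.

{\sl Case 2.} Let $\g=\gl_n$. Split the coordinates into blocks of sizes $a_1,\dots,a_{k-1}$, and let $W'$ be the product of the corresponding symmetric groups. Then $\deg\Delta'=\sum\binom{a_i}2=\ell(e)$. Put $\Delta''=\Delta'$. Choose a monic polynomial $U$ of degree $k$ with distinct critical points $z_1,\dots,z_{k-1}$.

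{\sl Case 3.} Let $\g=\spl_{2n}$ or $\so_{2n+1}$. In the symplectic case form the pairs $(a_1,a_2),\dots,(a_{k-3},a_{k-2})$; the remaining column is even, $a_{k-1}=2l_0$. In the orthogonal case form the pairs $(a_2,a_3),\dots,(a_{k-2},a_{k-1})$; the remaining column is odd, $a_1=2l_0+1$. The two entries of each pair $(a,a')$ have the same parity. We have $2\dim\g^e=\sum a_i^2\pm\sum(-1)^{i-1}a_i$, with the plus sign for $\spl_{2n}$. In both cases this gives
$$
4\ell(e)=4l_0^2+\sum_{\rm pairs}(a^2+a'^{\,2}-2a').
$$
For the $i$-th pair, $1\le i<k/2$, put $(l_i,l_i')=(a'/2,\,a/2)$ if its entries are even, and $(l_i,l_i')=((a+1)/2,\,(a'-1)/2)$ if they are odd. Then
$$
n=l_0+\sum_{i\ge1}(l_i+l_i'),\qquad \ell(e)=l_0^2+\sum_{i\ge1}\bigl(l_i(l_i-1)+l_i'^{\,2}\bigr).
$$
Split the coordinates into a block number $0$ of size $l_0$ and blocks of sizes $l_i+l_i'$. Let $W'$ be of type $B_{l_0}\times\prod_i(D_{l_i}\times B_{l_i'})$, so that $\deg\Delta'=\ell(e)$.

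Let $\Delta''\in V^*$ be the antisymmetrization of $\Delta'$ over the permutations within each block $i\ge1$. Its factor for block $i\ge1$ is a nonzero multiple of the alternant with the distinct exponents $0,2,\dots,2l_i-2$ and $1,3,\dots,2l_i'-1$. So it is a nonzero multiple of a Vandermonde determinant times a Schur polynomial. The latter does not vanish at $(z,\dots,z)$ when $z\ne0$. Choose an even monic polynomial $U$ of degree $k$ with $k-1$ distinct critical points $z_0=0$ and $\pm z_i$, $1\le i<k/2$.

\medskip

We finish Cases 2 and 3 together. Let $x^0\in\ct$ be the point whose coordinates in block $i$ all equal $z_i$. Let $\Delta_0$ be the product of the positive roots vanishing at $x^0$. By construction, each of $\Delta$ and $\Delta''$ is $\Delta_0$ times a polynomial that does not vanish at $x^0$. Put $\Phi(x)=\sum_j\bigl(U(x_j)-U(x^0_j)\bigr)$.

Suppose that $\omega=df\we\eta$. By~(\ref{low}) we have $d\eta=0$ and $d\Phi\we\eta=\kappa\,\omega$ with a constant $\kappa\ne0$. Pairing with $\Delta''\in V^*$, we get a scalar polynomial form $\eta''$ such that
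$$
d\bigl(e^{\tau\Phi}\eta''\bigr)=\kappa\tau\,e^{\tau\Phi}\Delta''\Delta\,dx\qquad\mbox{for all }\tau>0 .
$$
Choose $\varepsilon_i\in\C$ with $\varepsilon_i^2\,U''(z_i)=-2$. Integrate this identity over the chain given by $x_j=z_i+\varepsilon_iv_j$ for $j$ in block $i$, where $v$ runs over a small ball around the origin of $\mathbb R^n$. On this chain $\Phi=-|v|^2+O(|v|^3)$, and $\Delta_0(x)$ is a nonzero constant times $\Delta_0(v)$. By Stokes' theorem the integral of the left side decays exponentially as $\tau\to\infty$. By Laplace's method the integral of the right side is asymptotic to a nonzero constant times
$$
\tau^{1-n/2-\deg\Delta_0}\int_{\mathbb R^n}\Delta_0(v)^2\,e^{-|v|^2}\,dv .
$$
The last integral is positive, and we have a contradiction.\Qed

With the choice made in Proposition~\ref{choice} we have $D=D(e)$ by~(\ref{De}), and so $m-1+c=\alpha_m(e)$. Proposition~\ref{desc} shows that $\omega u$ is not exact. Proposition~\ref{root} then gives $b_I(-\alpha_m(e))=0$, and Theorem~\ref{main} is proved.

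\section{Nilpotent cones and traces of powers}\label{nc}

Let $a,b$ be integers with $1\le a\le b<a+n$. Define
$$
I_{a,b}=\left\{\begin{array}{ll}
(\tr X^a,\ \tr X^{a+1},\dots,\tr X^b)&\mbox{if }\g=\gl_n,\\[3pt]
(\tr X^{2a},\ \tr X^{2a+2},\dots,\tr X^{2b})&\mbox{if }\g=\spl_{2n}\mbox{ or }\so_{2n+1}.
\end{array}\right.
$$
We write $e_\lambda$ for a nilpotent element of $\g$ of Jordan type $\lambda$, and put $n(\lambda)=\sum(i-1)\lambda_i$.

\begin{thm}\label{traces}
The strong monodromy conjecture holds for the ideals $I_{a,b}$ over every $p$-adic field. More precisely, consider the number $b-a+1$ together with the following numbers, for $a\le k\le b$. If $\g=\gl_n$, take
\begin{equation}\label{typeA}
\frac1k\left(\binom{n+1}2+n(\lambda)+\binom{k-a+1}2\right),\qquad \lambda\vdash n,\quad\lambda_1<k .
\end{equation}
If $\g=\spl_{2n}$ or $\so_{2n+1}$, take
$$
\frac{D(e_\lambda)+(k-a)(k-a+1)}{2k},
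$$
where $\lambda$ runs over the Jordan types occurring in $\g$ with $\lambda_1<2k$. The negatives of these numbers are roots of the Bernstein--Sato polynomial of $I_{a,b}$, and they include the real parts of all poles of $Z_\phi(s)$.
\end{thm}

\Proof Suppose that $m$ consecutive power sums of positive degree vanish at a nonzero point $x\in\C^n$. By the Vandermonde determinant, the coordinates of $x$ take more than $m$ distinct nonzero values. By the same determinant, the Jacobian matrix of these power sums has rank $m$ at $x$. So the generators of $I_{a,b}$ are transversal for $\gl_n$. For the other two algebras the argument applies with $x_j^2$ in place of $x_j$.

The differential of a generator $\tr X^j$ vanishes at $e_\lambda$ exactly when $\lambda_1<j$. For $\gl_n$ we have $D(e_\lambda)=\binom{n+1}2+n(\lambda)$. Now apply Theorem~\ref{main}.\Qed

The ideal of the nilpotent cone is $I_{1,n}$, while $I_{k,k}$ is principal.

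\begin{cor}
The strong monodromy conjecture holds for the nilpotent cones of $\gl_n$, $\spl_{2n}$ and $\so_{2n+1}$, and for the polynomials $\tr X^k$ on $\gl_n$, for all $n$ and $k$.\Qed
\end{cor}

\noindent
{\bf Remarks.} 1. We do not claim that every number in Theorem~\ref{traces} comes from an actual pole, or that there are no further roots. Nor have we compared the orders of the poles with the multiplicities of the roots.

2. The nilpotent cones of type $D$ and of the exceptional types are not covered by Theorem~\ref{main}. In type $D_n$ with $n$ large, for instance, the basic invariants are not transversal, because the Pfaffian restricts to $x_1\cdots x_n$.

\medskip

We close with the nilpotent cone of $\gl_4$, for which $a=1$ and $b=4$. The values of~(\ref{typeA}) are as follows.
$$
\begin{array}{c|cccc}
 &(3,1)&(2,2)&(2,1,1)&(1,1,1,1)\\ \hline
k=2& & & &17/2\\
k=3& &5&16/3&19/3\\
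k=4&17/4&9/2&19/4&11/2
\end{array}
$$
So the Bernstein--Sato polynomial of this cone vanishes at $-4$ and at the negatives of the eight entries. Over any $p$-adic field, the poles of its zeta function lie on the corresponding nine vertical lines.

\end{document}
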